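# Sharp pointwise convergence for fractional Schrödinger equations: order less than one in the plane, and restricted directions on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<a<1$ we solve Carleson's convergence problem for $e^{it(-\Delta)^{a/2}}$ on $\mathbb R^2$, up to the endpoint: the critical Sobolev exponent is $a/3$. This follows from a weighted $L^2$ estimate for negatively curved surfaces, whose exponent is determined by the order of contact of lines with the surface. For $a>1$ we also find the critical exponent for convergence along a compact set of directions on $\mathbb R$. It is $\max(1/4,\beta/2)$, where $\beta$ is the upper Minkowski dimension of the set.

## 1. Introduction

Let $U_t=e^{it(-\Delta)^{a/2}}$ on $\mathbb R^n$, and let $\Theta\subset\mathbb R^n$ be nonempty and compact. We ask for which $s\ge0$ one has
$$\lim_{t\to0}\ \sup_{\theta\in\Theta}|U_tf(x+t\theta)-f(x)|=0\quad\text{a.e., for every } f\in H^s(\mathbb R^n).\tag{1}$$

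### Previous results

The case $\Theta=\{0\}$ is Carleson's problem.

* For $a=2$ the critical exponent is $n/(2(n+1))$. This is due to Carleson [C] and Dahlberg–Kenig [DK] for $n=1$, and to Bourgain [B], Du–Guth–Li [DGL] and Du–Zhang [DZ] for $n\ge2$. The preprints [O] treat the endpoint.
* For $a>1$, the condition $s\ge1/4$ is necessary and sufficient when $n=1$ (Sjölin [Sj]). In general $s>n/(2(n+1))$ is sufficient (Cho–Ko [CK]).
* For $0<a<1$, the critical exponent is $a/4$ on the line and for radial data (Walther [W1, W2]). For $n\ge2$ the best sufficient condition I know of is Cowling's $s>a/2$ [Co]; see the recent account in [JK]. The sharp exponent is listed as open in [LWY].

The difficulty for $a<1$ is that the graph of $|\xi|^a$ is saddle-shaped. For the model saddle $\xi_1\xi_2$, the elementary exponent $1/2$ cannot be lowered (Rogers–Vargas–Vega [RVV]). Weighted estimates for saddle-shaped quadrics are in [BEH, KW].

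For $n=1$ and general $\Theta$ of upper Minkowski dimension $\beta$, (1) holds when $s>(1+\beta)/4$. This was proved by Cho–Lee–Vargas [CLV] for $a=2$ and by Shiraki [Sh] for $a>1$. The exponent is sharp for the $L^4$ maximal estimate. Whether it is necessary for (1) when $0<\beta<1$ is stated as open in [CS].

### New results

**Theorem 1.** *Let $0<a<1$, $n=2$ and $\Theta=\{\theta\}$. Put $s_\theta=a/3$ if $\theta=0$, and $s_\theta=1/2-a/6$ otherwise. If $s>s_\theta$, then*
$$\Big\|\sup_{|t|\le1}|U_tf(\cdot+t\theta)|\Big\|_{L^2(\mathbb R^2)}\lesssim\|f\|_{H^s},$$
*and (1) holds. If $s<s_\theta$, then (1) fails, and it fails in every dimension $n\ge2$.*

In particular, the critical exponent for linear gravity water waves on a two-dimensional surface ($a=1/2$) is $1/6$.

Theorem 1 is a consequence of a general result. Let $\phi$ be smooth and real near a compact set $\Omega\subset\mathbb R^2$, and let $k\ge3$. Assume that near $\Omega$
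$$\det D^2\phi<0,\qquad \sum_{j=2}^k|\partial_v^j\phi|>0\quad\text{for every unit vector }v.\tag{2}$$
The second condition says that no line has contact of order greater than $k$ with the graph of $\phi$.

**Theorem 2.** *Assume (2), and let $R\ge1$ and $\varepsilon>0$.*

*(a) Let $0<d<3$, and let $\mu$ be a measure on $\mathbb R^3$ with*
$$\mu(B(z,r))\le r^{3-d}\qquad(z\in\mathbb R^3,\ r\ge1).\tag{3}$$
*If $\widehat F$ is supported in $\{(\xi,\phi(\xi)+h):\xi\in\Omega,\ |h|\le R^{-1}\}$, then*
$$\int|F|^2\,d\mu\lesssim_\varepsilon R^{-\kappa+\varepsilon}\|F\|_2^2,\qquad \kappa=\frac{d^2}{3d+k-3}.$$

*(b) If $\widehat g$ is supported in $\Omega$, then*
$$\Big\|\sup_{|t|\le R}|e^{it\phi(D)}g|\Big\|_{L^2(\mathbb R^2)}\lesssim_\varepsilon R^{\frac12-\frac1{2k}+\varepsilon}\|g\|_2.$$
*This exponent is sharp if some non-horizontal line has contact of order $k$ with the graph over an interior point of $\Omega$.*

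For $k=3$, part (a) has the same exponent $\kappa=d/3$ as the Du–Zhang estimate for the elliptic paraboloid.

**Theorem 3.** *Let $n=1$ and $a>1$, and let $\Theta$ have upper Minkowski dimension $\beta$. If $s\ge1/4$ and $s>\beta/2$, then*
$$\Big\|\sup_{|t|\le1,\ \theta\in\Theta}|U_tf(\cdot+t\theta)|\Big\|_{L^2(-1,1)}\lesssim\|f\|_{H^s},$$
*and (1) holds. For every such $\Theta$, (1) fails if $s<\max(1/4,\beta/2)$.*

So $(1+\beta)/4$ is never the critical exponent when $0<\beta<1$.

As usual, the maximal estimates are proved for band-limited data. By density they provide a version of $U_tf(x+t\theta)$ that is continuous in $(t,\theta)$ for a.e. $x$, and (1) follows. Failure is proved in a form independent of the version: there are $f\in H^s$, $t_j\to0$ and $\theta_j\in\Theta$ such that $U_{t_j}f(x+t_j\theta_j)$ is unbounded on a set of positive measure.

The endpoint in Theorem 1, the endpoint $s=\beta/2$ in Theorem 3, and the sharp exponent for $a<1$, $n\ge3$ are not settled here.

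### Method

Sections 3 and 4 adapt the Du–Zhang induction, which rests on the broad–narrow method of Bourgain–Guth [BG], to arbitrary negatively curved surfaces. Frequency squares are replaced by rectangles along asymptotic directions, in the spirit of [BMV, GO, GMO].

The resulting estimate is too weak when the weight concentrates on plates perpendicular to an asymptotic direction. Section 5 removes this loss. By (2), such a plate is relevant only to a few small frequency regions. A greedy selection assigns to each point of space a small number of exceptional regions, and a second induction handles those.

## 2. Tools

Let $\Psi(z)=c(1+|z|)^{-10}$ on $\mathbb R^3$, with $\int\Psi=1$, and put $\Psi_\rho=\rho^3\Psi(\rho\,\cdot)$. If $\widehat G$ is supported in a ball of radius $O(\rho)$, then
$$|G|^p\lesssim|G|^p*\Psi_\rho\qquad(p=1,2).\tag{4}$$

For a function $\nu\ge0$ write $\nu(E)=\int_E\nu$. For a symmetric convex body $P$ put
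$$D_\nu(P)=\sup_z\frac{\nu(z+P)}{|P|}.$$
Averaging over translates of $P$ shows that
$$P\subset CP'\quad\Longrightarrow\quad D_\nu(P')\lesssim_C D_\nu(P).\tag{5}$$

We use two deep theorems.

**Trilinear restriction** [BCT, Theorem 1.16]. Let $S^j:\sigma_j\to\mathbb R^3$, $j=1,2,3$, be maps on squares of side at most $1$, with bounded $C^2$ norms. Suppose the three normals $\partial_1S^j\times\partial_2S^j$ always have determinant at least $\gamma>0$ in absolute value. Then, on any ball $B_r$ of radius $r\ge1$,
$$\int_{B_r}\prod_{j=1}^3\Big|\int_{\sigma_j} e^{iz\cdot S^j(y)}g_j(y)\,dy\Big|\,dz\lesssim_{\gamma,\varepsilon}r^\varepsilon\prod_{j=1}^3\|g_j\|_2 .$$

**Decoupling** [BD, Theorem 1.1 and §7, combined with Fubini's theorem]. Let $G$ satisfy $|G''|\sim1$ and $|G'''|\lesssim1$ on an interval of length $O(1)$. Let $J$ range over boundedly overlapping subintervals of length $\sim\eta$. If $\widehat{f_J}$ is supported in $\{(X,Y):X\in J,\ |Y-G(X)|\lesssim\eta^2\}\times\mathbb R$, then
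$$\Big\|\sum_Jf_J\Big\|_{L^6(\mathbb R^3)}^2\lesssim_\varepsilon\eta^{-\varepsilon}\sum_J\|f_J\|_{L^6(\mathbb R^3)}^2 .$$

In Sections 3–5 we fix an integer $N\ge10$ and prove Theorem 2(a) with a loss $R^{O(1/N)}$. We may assume that $R$ is a large power of $2$. Constants may depend on $\phi,\Omega,k,d,N$. In Sections 3 and 4 they depend on the parameter $K$ introduced below only when this is indicated.

## 3. Decoupling along shadow curves

### Asymptotic coordinates

Since $\det D^2\phi<0$, the null directions of $D^2\phi$ locally form two smooth transverse line fields. Their first integrals give local coordinates $u\mapsto\xi(u)$ in which $\partial_1\xi$ and $\partial_2\xi$ are null.

Put $\Sigma(u)=(\xi(u),\phi(\xi(u)))$, and let subscripts on $\Sigma$ denote derivatives. In the frame $\Sigma_1,\Sigma_2,e_3$,
$$\Sigma_{ij}=\Gamma_{ij}^1\Sigma_1+\Gamma_{ij}^2\Sigma_2+b_{ij}e_3,\qquad b_{11}=b_{22}=0,\quad b_{12}=b\ne0.\tag{6}$$

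After a finite decomposition, we may assume that $\widehat F$ lies over $\xi(\tau_0)$, where $\tau_0$ is a small dyadic square of side $r_0$. A *rectangle* will mean a product of dyadic intervals
$$\tau=u_\tau+[0,r_1)\times[0,r_2)\subset\tau_0.$$
Define $F_\tau$ by $\widehat{F_\tau}=\widehat F\,1_{\xi(\tau)\times\mathbb R}$. Let $\Lambda_\tau$ be the matrix with columns $r_1\Sigma_1(u_\tau)$, $r_2\Sigma_2(u_\tau)$ and $r_1r_2b(u_\tau)e_3$. Set
$$S^\tau(y)=\Lambda_\tau^{-1}\big(\Sigma(u_\tau+(r_1y_1,r_2y_2))-\Sigma(u_\tau)\big),\qquad y\in\mathcal D=[-10,10]^2 .$$
Then $S^\tau$ satisfies (6) with coefficients
$$\Gamma^{l,\tau}_{ij}(y)=\frac{r_ir_j}{r_l}\,\Gamma^l_{ij}(u),\qquad b^\tau(y)=\frac{b(u)}{b(u_\tau)},\qquad u=u_\tau+(r_1y_1,r_2y_2).$$

Call $\tau$ *admissible* if all the $\Gamma^{l,\tau}_{ij}$ and $b^\tau-1$, together with their partial derivatives of order at most $N$, are bounded by $\delta$ on $\mathcal D$. We have $S^\tau(0)=0$ and $S_i^\tau(0)=e_i$. So Gronwall's inequality along rays, followed by differentiation of (6), gives for admissible $\tau$
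$$\|S^\tau-(y_1,y_2,y_1y_2)\|_{C^{N+2}(\mathcal D)}\le C_N\delta.\tag{7}$$

Fix $\delta$ small in terms of $N$. Then take $r_0$ so small that all squares are admissible and, for any rectangle, the required bounds can fail only for $\Gamma_{11}^{2,\tau}$ and $\Gamma_{22}^{1,\tau}$.

### The decoupling lemma

Let $K=L^N$, where $L$ is a large power of $2$. Fix an admissible $\tau$, identify it with $[0,1)^2$ through $y$, and write $S=S^\tau$. Let $\mathbf n(y)$ be the normal to $S$ with third coordinate $1$. By (7), it is $O(\delta)$-close to $(-y_2,-y_1,1)$ in $C^{N+1}$.

A *child* of $\tau$ is an admissible subrectangle whose sides in the $y$ coordinates are $\ell\times K^{-1}$ or $K^{-1}\times\ell$, with $K^{-1}\le\ell\le1$. Each point lies in $O(\log K)$ children.

**Lemma 4.** *Fix $C_1$, and let $L$ be sufficiently large. For every unit vector $v\in\mathbb R^3$, the set*
$$Z_v=\{y\in[0,1)^2:|v\cdot\mathbf n(y)|\le C_1/K\}$$
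*is covered by a family $\mathcal T_v$ of disjoint children such that*
$$\Big\|\sum_{\tau'\in\mathcal T_v}G_{\tau'}\Big\|_6^2\lesssim K^{3/N}\sum_{\tau'\in\mathcal T_v}\|G_{\tau'}\|_6^2$$
*whenever each $\widehat{G_{\tau'}}$ is supported within $O(K^{-2})$ of $S(\tau')$.*

*Proof.* We drop the superscript $\tau$ from the coefficients.

**Step 1: the curve.** Suppose $Z_v\neq\emptyset$. Then $|v_3|\le|v_1|+|v_2|+O(\delta+K^{-1})$. After interchanging the indices $1,2$ if necessary and multiplying $v$ by a bounded scalar, we may assume that $v_1=1$, $|v_2|\le1$ and $|v_3|\le3$.

The function $v\cdot\mathbf n$ is $C^1$-close to $v_3-y_2-v_2y_1$. Hence its zero set over $[-1,2]$ is a graph $(t,\psi(t))$ in $\mathcal D$, and $|y_2-\psi(y_1)|\lesssim K^{-1}$ on $Z_v$.

Along this graph $v=\alpha_1S_1+\alpha_2S_2$, with $\alpha_1=1+O(\delta)$. Differentiate along the graph and take the coefficient of $e_3$ using (6). This gives $\alpha_1\psi'+\alpha_2=0$. Therefore
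$$v=\alpha_1(S_1-\psi'S_2).\tag{8}$$
The coefficients of $v$ in the frame $S_1,S_2,e_3$ are bounded in $C^{N+1}(\mathcal D)$, so $\|\psi\|_{C^{N+2}}\lesssim1$.

The derivative of $S_1-\psi'S_2$ along the graph is $S_{11}-(\psi')^2S_{22}-\psi''S_2$. By (8) it is parallel to $S_1-\psi'S_2$. Hence
$$\psi''=\Gamma_{11}^2+\Gamma_{11}^1\psi'-\Gamma_{22}^2(\psi')^2-\Gamma_{22}^1(\psi')^3,\tag{9}$$
with the coefficients evaluated at $(t,\psi(t))$.

**Step 2: the partition.** Divide $[0,1)$ into $L$ equal intervals $I_0$. On each, let $p$ be the Taylor polynomial of $\psi'$ of degree $N$ at the left endpoint. Then
$$|\psi^{(j+1)}-p^{(j)}|\lesssim L^{j-N-1}\quad\text{on }30I_0,\qquad 0\le j\le N.$$

Bisect $I_0$ repeatedly. Stop at an interval $I$ when $|I|=K^{-1}$, or when all complex zeros of $p$ are at distance at least $100|I|$ from $I$. If $p\equiv0$, stop at once. Only $O(1)$ intervals of each generation are bisected, so we obtain $O(L\log K)$ intervals $I$ in total.

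Suppose $|I|>K^{-1}$, and put $m_I=\sup_I|p|\lesssim1$. Factoring $p$ shows that $|p|\sim m_I$ and $|I|^j|p^{(j)}|\lesssim m_I$ on $30I$. Thus, on $30I$,
$$|I|^j|\psi^{(j+1)}|\lesssim m_I+K^{-1}\quad(0\le j\le N),\qquad |\psi'|\sim m_I\ \text{ if }Km_I|I|\ge1.\tag{10}$$
Let $\ell_I$ be the largest dyadic number not exceeding
$$\max\{K^{-1},\ c\min(|I|,(Km_I)^{-1})\},$$
where $c$ is a small constant chosen in Step 3. If $|I|=K^{-1}$, put $\ell_I=K^{-1}$.

Partition each strip $I\times[0,1)$ into $\ell_I\times K^{-1}$ rectangles, and let $\mathcal T_v$ consist of those meeting $Z_v$. We have $\ell_I|\psi'|\lesssim K^{-1}$ on $30I$, uniformly in $c$. So each column of the partition contains $O(1)$ members of $\mathcal T_v$, and $|y_2-\psi(y_1)|\lesssim K^{-1}$ on their $30$-fold dilates.

**Step 3: admissibility.** Let $\tau'\in\mathcal T_v$ have corner $y^0$ and width $\ell=\ell_I$. Write $\Gamma=\Gamma_{11}^2$. The two coefficients to be checked are
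$$K\ell^2\,\Gamma\big(y^0+(\ell y_1,y_2/K)\big)\qquad\text{and}\qquad (K^2\ell)^{-1}\,\Gamma_{22}^1\big(y^0+(\ell y_1,y_2/K)\big).$$
The second inherits the required bounds from $\tau$. So does the first if $\ell=K^{-1}$, and we now assume $\ell>K^{-1}$.

Derivatives of the first coefficient that involve $y_2$ inherit their bounds. So does the $N$th derivative in $y_1$, because $K\ell^N\le KL^{-N}=1$. It remains to show that $K\ell^{i+2}|\partial_1^i\Gamma|\le\delta$ on the $30$-fold dilate of $\tau'$, for $0\le i<N$.

Differentiate (9) $i$ times. Every term except $(\partial_1^i\Gamma)(t,\psi(t))$ is a bounded multiple of some $\psi^{(j)}$ with $1\le j\le i+2$. Hence, on the dilate,
$$|\partial_1^i\Gamma(y)|\lesssim K^{-1}+\sum_{j=1}^{i+2}|\psi^{(j)}(y_1)|.$$
By (10), $\ell^j|\psi^{(j)}|\lesssim c/K$ for $1\le j\le N+1$. Therefore
$$K\ell^{i+2}|\partial_1^i\Gamma|\lesssim \ell^2+c\lesssim c,$$
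with constants independent of $c$. We fix $c$ so that this is at most $\delta$.

**Step 4: decoupling.** By Cauchy–Schwarz over the $O(K^{1/N}\log K)$ intervals $I$, it suffices to treat the rectangles over one $I$, with constant $O(K^{1/N})$. There are only $O(1)$ such rectangles unless $|I|>K^{-1}$ and $Km_I|I|$ is large. So assume this, and write $m=m_I$. Then $\ell_I\sim(Km)^{-1}$, and on $30I$ we have $|\psi'|\sim m$ and $|\psi''|\lesssim m/|I|$.

Project along $v$ by $\pi(\zeta)=(\zeta_2-v_2\zeta_1,\ \zeta_3-v_3\zeta_1)$. Put
$$\gamma(t)=\pi S(t,\psi(t)),\qquad T(t)=\pi S_2(t,\psi(t)).$$
By (7), $T$ is $O(\delta)$-close to $(1,t)$ in $C^2$. By (8), $\pi S_1=\psi'T$, so
$$\gamma'=2\psi'T.$$
Thus $|\gamma_1'|\sim m$ on $30I$, and $\gamma(30I)$ is the graph of a function $h$ with $h'(\gamma_1(t))=T_2(t)/T_1(t)$. Differentiating gives
$$|h''|\sim m^{-1},\qquad |h'''|\lesssim m^{-2}|I|^{-1}.$$

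For $y\in\tau'$, Taylor expansion in $y_2$ gives
$$\pi S(y)=\gamma(y_1)+O(K^{-1})\,T(y_1)+O(K^{-2}).$$
So the projection of $\operatorname{supp}\widehat{G_{\tau'}}$ lies within vertical distance $O(K^{-2}m^{-1})$ of the graph of $h$, over an interval of length $\sim K^{-1}$. These intervals have bounded overlap.

Subtract an affine function from $h$, and divide the two coordinates by $m|I|$ and $m|I|^2$ respectively. The decoupling theorem now applies with $\eta=(Km|I|)^{-1}\gtrsim K^{-1}$. ∎

## 4. A weighted estimate for all negatively curved surfaces

For a rectangle $\tau$ put
$$R_\tau=R|\tau|,\qquad P_\tau=(\Lambda_\tau^T)^{-1}[-\tfrac12,\tfrac12]^3.$$
If $\tau$ is admissible and $\sigma\subset\tau$ is any rectangle, then $\Lambda_\tau^{-1}\Lambda_\sigma$ is bounded, by (7). Hence
$$P_\tau\subset CP_\sigma.\tag{11}$$
Define
$$[\nu]_\tau=\max\big\{D_\nu(K^2P_\sigma)\,D_\nu(K^2R_\sigma P_\sigma):\ \sigma\subset\tau\text{ a rectangle},\ R_\sigma\ge1\big\}.$$

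**Proposition 5.** *If $K$ is sufficiently large, there is $C_*$ such that, for every admissible $\tau$ with $R_\tau\ge1$ and every function $\nu\ge0$,*
$$\int|F_\tau|^2\nu^{2/3}\le C_*R_\tau^{4/N}[\nu]_\tau^{1/3}\|F_\tau\|_2^2 .$$

*Proof.* We induct on the dyadic number $R_\tau$. Change variables by $\Lambda_\tau^T$ and modulate. Densities are unchanged, and both integrals acquire the same Jacobian. Now $P_\tau$ is the unit cube, and $F=F_\tau$ has Fourier support within $O(R_\tau^{-1})$ of $S([0,1]^2)$.

Tile $\mathbb R^3$ by dyadic cubes $B$ of side $K^2$. By Hölder's inequality,
$$\int|F|^2\nu^{2/3}\le\sum_B\|F\|_{L^6(B)}^2\,\nu(B)^{2/3}.\tag{12}$$
If $R_\tau<K^2$, then $\nu(B)^2\lesssim_K[\nu]_\tau$, and (4) gives $\sum_B\|F\|_{L^6(B)}^2\lesssim_K\|F\|_2^2$. This is the base case. Assume from now on that $R_\tau\ge K^2$.

Divide $[0,1)^2$ into squares $\sigma$ of side $K^{-1}$. Call $\sigma$ *significant* for $B$ if
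$$\|F_\sigma\|_{L^6(B)}\ge(2K^2)^{-1}\|F\|_{L^6(B)}.$$
Call $B$ *narrow* if the centres of all significant squares lie in one set $Z_v$. Otherwise call $B$ *broad*.

**Broad cubes.** The normals $\mathbf n$ at the significant centres lie in the plane $z_3=1$. Choose two of them at maximal distance $\Delta$. Since $B$ is broad, a third is farther than $C_1/K$ from the line through these two.

The resulting triangle has diameter $\Delta>C_1/K$ and area at least $C_1\Delta/(2K)$. Moving its vertices by $O(K^{-1})$ changes the area by $O(\Delta/K)$. We fix $C_1$ as a large absolute constant. Then the normals over the three doubled squares $2\sigma_j$ have determinant $\gtrsim K^{-2}$ in absolute value. Call such a triple *transverse*. By significance and (4),
$$\|F\|_{L^6(B)}^3\lesssim_K\sum_{\text{transverse triples}}\ \int_B\prod_{j=1}^3(|F_{\sigma_j}|*\Psi).\tag{13}$$

For any cube $Q$ let $\eta_Q$ be a Schwartz function adapted to $Q$, with $|\eta_Q|\ge1$ on $Q$ and Fourier support in $B(0,1/\operatorname{side}(Q))$. Let $Q$ range over the dyadic cubes of side $K^2R_\tau$, and put
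$$m_Q=\sum_\sigma\int|\eta_Q|^2\,(|F_\sigma|^2*\Psi),\qquad\text{so that}\qquad\sum_Qm_Q\lesssim\|F\|_2^2 .$$

Let $G_j$ be any translate of $F_{\sigma_j}$. The Fourier support of $\eta_QG_j$ is contained in the union of the surfaces $S(2\sigma_j)+he_3$, $|h|\lesssim R_\tau^{-1}$. Apply trilinear restriction to these surfaces, and then Cauchy–Schwarz in each parameter $h$. For a transverse triple we get
$$\int_Q\prod_j|G_j|\lesssim_KR_\tau^{-3/2+1/N}\prod_j\|\eta_QG_j\|_2 .$$
Integrating over the three translations against $\Psi$ and using (13),
$$\sum_{B\subset Q\text{ broad}}\|F\|_{L^6(B)}^3\lesssim_KR_\tau^{-3/2+1/N}m_Q^{3/2}.$$
Also
$$\sum_{B\subset Q}\nu(B)^2\le\nu(Q)\sup_B\nu(B)\lesssim_KR_\tau^3[\nu]_\tau .$$
Apply Hölder's inequality in each $Q$ and sum over $Q$. The broad cubes contribute at most
$$C_KR_\tau^{1/N}[\nu]_\tau^{1/3}\|F\|_2^2\tag{14}$$
to (12).

**Narrow cubes.** Each child is a union of squares $\sigma$, so $\mathcal T_v$ covers all the significant squares. The remaining squares contribute at most half of $\|F\|_{L^6(B)}$. Applying Lemma 4 to the functions $\eta_BF_{\tau'}$ gives
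$$\|F\|_{L^6(B)}^2\lesssim K^{3/N}\sum_{\tau'}\sum_{j\in\mathbb Z^3}(1+|j|)^{-10}\|F_{\tau'}(\cdot+K^2j)\|_{L^6(B)}^2 .$$
We have enlarged the sum to run over all children $\tau'$.

Fix $\tau'$ and $j$, and put $G=F_{\tau'}(\cdot+K^2j)$. Redistribute $\nu$ inside each cube by setting
$$\nu'=\nu(B)\,\frac{|G|^6}{\int_B|G|^6}\quad\text{on }B,$$
with $\nu'=\nu$ on $B$ if the denominator vanishes. Then
$$\sum_B\|G\|_{L^6(B)}^2\,\nu(B)^{2/3}=\int|G|^2(\nu')^{2/3}.$$

We have $\nu'(B)=\nu(B)$ for every $B$. By (11), every body $Y$ occurring in $[\,\cdot\,]_{\tau'}$ satisfies $K^2P_\tau\subset CY$. Hence $\nu'(z+Y)\le\nu(z+C'Y)$, and so $[\nu']_{\tau'}\lesssim[\nu]_\tau$, with a constant independent of $K$.

Since $1\le R_{\tau'}\le R_\tau/K$, the induction hypothesis applies to $G$ and $\nu'$. Moreover $\sum_{\tau'}\|F_{\tau'}\|_2^2\lesssim(\log K)\|F\|_2^2$. The narrow cubes therefore contribute at most
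$$CK^{-1/N}(\log K)\cdot C_*R_\tau^{4/N}[\nu]_\tau^{1/3}\|F\|_2^2 .$$
Choose $K$ so that $CK^{-1/N}\log K\le1/2$. Then choose $C_*$ large enough to absorb (14) and the base case. ∎

From now on $K$ is fixed.

## 5. Removing heavy plates

We now use the contact hypothesis in (2). Let $\mathbf t_i(u)=\Sigma_i(u)/|\Sigma_i(u)|$ be the two asymptotic directions in $\mathbb R^3$.

**Lemma 6.** *For $i\in\{1,2\}$, any unit vector $e$, and $0<\rho<1$, the set*
$$\{u\in\tau_0:|e\times\mathbf t_i(u)|\le\rho^{k-2}\}$$
*is covered by $O(1)$ discs of radius $\rho$.*

*Proof.* We may assume that $\eta=\rho^{k-2}$ is small and that the set is nonempty. We work in the coordinates $\xi$. After a rotation of these coordinates, $e$ is parallel to $(1,0,h)$ with $|h|\lesssim1$. Put $g=\partial_1\phi-h$.

The vector $\mathbf t_i$ is parallel to $(v,\partial_v\phi)$ for a unit vector $v$ with $\partial_v^2\phi=0$. So every point of our set satisfies
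$$|g|+|\partial_1g|\lesssim\eta .$$
At such a point, (2) gives $|\partial_2g|\gtrsim1$ and $\sum_{j=1}^{k-1}|\partial_1^jg|\gtrsim1$.

It suffices to work in a disc of small fixed radius about such a point. There $g=(\xi_2-\chi(\xi_1))\,q(\xi)$, where $\chi$ and $q$ are uniformly smooth and $|q|\sim1$. The points of our set in this disc satisfy
$$|\xi_2-\chi(\xi_1)|+|\chi'(\xi_1)|\lesssim\eta .$$
By Leibniz's rule, $|\chi^{(j)}|\gtrsim1$ at the centre for some $2\le j\le k-1$. This persists throughout the disc if its radius is small enough. By Rolle's theorem and the standard sublevel set estimate, $\{|\chi'|\lesssim\eta\}$ consists of $O(1)$ intervals of length $O(\eta^{1/(j-1)})=O(\rho)$. Since $\eta\le\rho$, the lemma follows. ∎

For $1\le p\le q$ and a unit vector $e$, define the plate
$$\Pi_{p,q}(e)=\{z:|z|\le q,\ |z\cdot e|\le p\}.$$

**Lemma 7.** *Suppose $w\,dz$ satisfies (3). Divide a dyadic square $\omega\subset\tau_0$ of side $\rho$ into $M^2$ equal squares $\omega'$, and put $\vartheta=(\rho/M)^{k-2}$. Fix $i\in\{1,2\}$ and $1\le p\le q$. Then there are sets $Y_{\omega'}\subset\mathbb R^3$ with $\sum_{\omega'}1_{Y_{\omega'}}\lesssim1$ such that $w_{\omega'}=w\,1_{\mathbb R^3\setminus Y_{\omega'}}$ satisfies*
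$$D_{w_{\omega'}}\big(\Pi_{p,q}(\mathbf t_i(u))\big)\lesssim(\rho/\vartheta)^{1/2}(pq\rho)^{-d/2}\qquad\text{for all }u\in\omega'.\tag{15}$$

*Proof.* By (3), a box $T$ all of whose sides are at least $r\ge1$ satisfies
$$w(T)\lesssim r^{-d}|T|.\tag{16}$$
If $p\ge q\rho$, this gives (15) with $Y_{\omega'}=\emptyset$, because $\vartheta\le\rho$.

Suppose $p<q\rho$. Tile $\mathbb R^3$ by boxes $T$ of dimensions $q\rho\times q\times q$, with short side parallel to $\mathbf t_i(u_\omega)$. For $u\in\omega$, any translate of $\Pi_{p,q}(\mathbf t_i(u))$ meets $O(1)$ tiles. Put
$$H=(\rho/\vartheta)^{1/2}(pq\rho)^{-d/2}pq^2 .$$

In each tile $T$ run the following procedure. If a translate of some $\Pi_{p,q}(e)$ contains unlabelled points of $T$ of total $w$-mass greater than $H$, select that plate and give those points the label $e$. Repeat while this is possible. At most $w(T)/H$ plates are selected.

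Let $Y_{\omega'}$ be the set of points whose label $e$ satisfies $|e\times\mathbf t_i(u)|\le\vartheta$ for some $u\in\omega'$. Each point has at most one label. By Lemma 6 at scale $\rho/M$, each point therefore lies in $O(1)$ of the sets $Y_{\omega'}$.

Let $u\in\omega'$, and let $\Pi$ be a translate of $\Pi_{p,q}(\mathbf t_i(u))$. The unlabelled part of $\Pi\cap T$ has mass at most $H$.

Every labelled point of $(\Pi\cap T)\setminus Y_{\omega'}$ lies in a selected plate whose normal makes an angle greater than $\vartheta$ with $\pm\mathbf t_i(u)$. The intersection of such a plate with $\Pi$ fits in a box of dimensions comparable to $p\times(p/\vartheta)\times q$. Applying (16) to this box and to $T$,
$$w_{\omega'}(\Pi\cap T)\lesssim H+\frac{(q\rho)^{-d}q^3\rho}{H}\cdot\frac{p^{2-d}q}{\vartheta}=2H .$$
Sum over the $O(1)$ relevant tiles and divide by $|\Pi|\sim pq^2$. ∎

### Proof of Theorem 2(a)

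Let $A(\rho)$ be the best constant in
$$\int|F_\omega|^2\,d\mu\le A(\rho)\|F_\omega\|_2^2,$$
taken over all $F$ as in the theorem, all $\mu$ satisfying (3), and all dyadic squares $\omega\subset\tau_0$ of side $\rho\ge R^{-1}$.

By (4), $\int|F_\omega|^2d\mu\lesssim\int|F_\omega|^2w$, where $w=\mu*\Psi_\rho$. This weight satisfies (3) and $w\lesssim\rho^d$. In particular,
$$A(\rho)\lesssim\rho^d.\tag{17}$$

Put $\rho_*=R^{-\kappa/d}\ge R^{-1/3}$, and let $M\sim R^{1/N}$ be dyadic. Suppose $\rho\ge\rho_*$. Apply Lemma 7 for both values of $i$ and all dyadic $1\le p\le q\le R$. For each $\omega'$, let $Y_{\omega'}$ now be the union of the resulting sets, and define $w_{\omega'}$ accordingly. Then (15) holds for all these $i,p,q$, and the sets $Y_{\omega'}$ have overlap $O((\log R)^2)$.

At each point $z$, split $F_\omega=\sum F_{\omega'}$ according to whether $z\in Y_{\omega'}$. Cauchy–Schwarz gives
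$$\int|F_\omega|^2w\lesssim(\log R)^2\sum_{\omega'}\int|F_{\omega'}|^2w+M^2\sum_{\omega'}\int|F_{\omega'}|^2w_{\omega'}.\tag{18}$$
The first sum is at most $A(\rho/M)\|F_\omega\|_2^2$.

For the second sum, note that $\omega'$ is admissible and $R|\omega'|\ge1$. We apply Proposition 5 with
$$\nu=w_{\omega'}^{3/2}\lesssim\rho^{d/2}w_{\omega'}.$$
Let $\sigma\subset\omega'$ be a rectangle with $R_\sigma\ge1$ and sides $r_i\ge r_j$, where $\{i,j\}=\{1,2\}$. By the definition of $P_\sigma$,
$$\Pi_{1/r_i,\,1/r_j}(\mathbf t_i(u_\sigma))\subset CP_\sigma,\qquad \Pi_{Rr_j,\,Rr_i}(\mathbf t_i(u_\sigma))\subset CR_\sigma P_\sigma .$$
The four lengths here are dyadic numbers in $[1,R]$, and their product is $R^2$. So (5) and (15) give
$$[\nu]_{\omega'}\lesssim\rho^d\cdot\frac\rho\vartheta\cdot(R\rho)^{-d}=M^{k-2}\rho^{3-k}R^{-d}\le M^{k-2}\rho_*^{3-k}R^{-d}=M^{k-2}R^{-3\kappa}.$$

Thus (18) yields, for $\rho\ge\rho_*$,
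$$A(\rho)\lesssim(\log R)^2A(\rho/M)+M^{k}R^{4/N}R^{-\kappa}.$$
Start at $\rho=r_0$ and iterate until $\rho<\rho_*$. This takes at most $N$ steps. At the last scale, (17) gives $A(\rho)\lesssim R^{-\kappa}$. Hence
$$A(r_0)\lesssim(\log R)^{2N}R^{(k+4)/N}R^{-\kappa}.$$
Since $N$ is arbitrary, Theorem 2(a) follows. ∎

## 6. Proofs of Theorems 2(b) and 1

### Upper bounds

Let $\theta'\in\mathbb R^2$, and let $t(x)\in[-R,R]$ be measurable. Let $\mu$ be the image of Lebesgue measure under $x\mapsto(x+t(x)\theta',t(x))$. The preimage of a ball of radius $r$ lies within distance $r$ of a segment of length $2r|\theta'|$. So $\mu(B(z,r))\lesssim(1+|\theta'|)r^2$.

Take a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\widehat\chi\subset[-1,1]$. Put $F(x,t)=\chi(t/R)e^{it\phi(D)}g(x)$, so that $\|F\|_2^2\sim R\|g\|_2^2$. Theorem 2(a) with $d=1$ gives
$$\Big\|\sup_{|t|\le R}|e^{it\phi(D)}g(\cdot+t\theta')|\Big\|_2^2\lesssim_\varepsilon(1+|\theta'|)R^{1-1/k+\varepsilon}\|g\|_2^2 .\tag{19}$$
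The case $\theta'=0$ is the estimate in Theorem 2(b).

Now let $\phi=|\xi|^a$ with $0<a<1$. For unit vectors $\xi,v$ and $c=\xi\cdot v$,
$$\partial_v\phi=ac,\qquad\partial_v^2\phi=a\big(1-(2-a)c^2\big),\qquad\partial_v^3\phi=a(a-2)c\big(3-(4-a)c^2\big).$$
The Hessian has eigenvalues $a$ and $a(a-1)$. If $\partial_v^2\phi=0$, then $c^2=1/(2-a)$, and so
$$\partial_v^3\phi=-2a(1-a)c\ne0,\qquad\partial_v\phi\ne0.\tag{20}$$
By homogeneity, (2) holds with $k=3$ away from the origin.

Suppose $\widehat f$ is supported where $|\xi|\sim\lambda\ge1$. Write $f=g(\lambda\,\cdot)$, and apply (19) with $R=\lambda^a$ and $\theta'=\lambda^{1-a}\theta$. This gives
$$\Big\|\sup_{|t|\le1}|U_tf(\cdot+t\theta)|\Big\|_2^2\lesssim(1+\lambda^{1-a}|\theta|)\lambda^{2a/3+\varepsilon}\|f\|_2^2\lesssim\lambda^{2s_\theta+\varepsilon}\|f\|_2^2 .$$
Frequencies $|\xi|\lesssim1$ are handled by the fundamental theorem of calculus in $t$. Summing over dyadic $\lambda$ proves the positive part of Theorem 1.

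### From examples to divergence

The next lemma is a form of Stein's maximal principle [St]. Let $\mathbb B$ be the unit ball of $\mathbb R^n$.

**Lemma 8.** *Suppose that for every small $T>0$ the ratio*
$$\Big|\Big\{x\in\mathbb B:\sup_{0<t\le T,\ \theta\in\Theta}|U_tg(x+t\theta)|>1\Big\}\Big|\Big/\|g\|_{H^s}^2$$
*is unbounded over band-limited $g\in L^2$. Then (1) fails, in the sense described in Section 1.*

*Proof.* For each large $m$, take $T=1/m$. By continuity we can choose $g$ and finitely many pairs $(t,\theta)$ for which the ratio already exceeds $m$. List all these pairs in one sequence $(t_j,\theta_j)$. Then $t_j\to0$. Put $\mathcal Mf=\sup_j|U_{t_j}f(\cdot+t_j\theta_j)|$.

Suppose $\mathcal Mf<\infty$ a.e. for every $f\in H^s$. By Banach's principle, $|\{x\in\mathbb B:\mathcal Mf>1\}|\to0$ as $\|f\|_{H^s}\to0$.

Given $g$, let $E=\{x\in\mathbb B:\mathcal Mg>1\}$, and suppose $|E|>0$. Form
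$$f=\sum_{i=1}^{\lceil1/|E|\rceil}\pm g(\cdot-y_i),$$
with independent random signs and independent $y_i$ uniform in $2\mathbb B$. Each $x\in\mathbb B$ lies in some $E+y_i$ with probability $\gtrsim1$. Given that event, $\mathcal Mf(x)>1$ with probability at least $1/2$.

So the expected measure of $\{x\in\mathbb B:\mathcal Mf>1\}$ is $\gtrsim1$, while $\mathbb E\|f\|_{H^s}^2\lesssim\|g\|_{H^s}^2/|E|$. By Chebyshev's inequality and Banach's principle, $|E|\lesssim\|g\|_{H^s}^2$. This contradicts the choice of the sequence. ∎

### Lower bounds

Work in any dimension $n\ge2$. Suppose $\partial_v^j\phi(\xi_0)=0$ for $2\le j<k$. Let $Q$ be the box centred at $\xi_0$ with side $R^{-1/k}$ along $v$ and all other sides $R^{1/k-1}$. Let $Q^*$ be the dual box centred at the origin.

On $Q$, the function $\phi$ differs by $O(R^{-1})$ from its affine approximation at $\xi_0$. Put $\widehat g=|Q|^{-1}1_Q$, so that $\|g\|_2^2\sim|Q^*|$. For a small constant $c_0$,
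$$|e^{it\phi(D)}g(x)|\gtrsim1\qquad\text{if }|t|\le c_0R\text{ and }x+t\nabla\phi(\xi_0)\in c_0Q^* .$$
Hence, for $T\le c_0$, we have $\sup_{0<t\le TR}|e^{it\phi(D)}g(x+t\theta')|\gtrsim1$ on the set
$$E=\bigcup_{0<t\le TR}\big(c_0Q^*-t(\theta'+\nabla\phi(\xi_0))\big).$$
Its measure satisfies
$$|E|\gtrsim T\,|v\cdot(\theta'+\nabla\phi(\xi_0))|\,R^{1-1/k}\,\|g\|_2^2 .$$
Taking $\theta'=0$ proves the sharpness statement in Theorem 2(b).

For $\phi=|\xi|^a$, take $k=3$ and unit vectors $\xi_0,v$ as in (20). If $\theta\ne0$, rotate the pair so that $v\cdot\theta\ne0$. Put $f=g(\lambda\,\cdot)$, $R=\lambda^a$ and $\theta'=\lambda^{1-a}\theta$. For small $T$ and large $\lambda$ we have $\lambda^{-1}E\subset\mathbb B$, and
$$\frac{|\lambda^{-1}E|}{\|f\|_{H^s}^2}\gtrsim T\lambda^{2(s_\theta-s)} .$$
If $s<s_\theta$, this is unbounded, and Lemma 8 completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

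Let $\mathcal N(r)$ be the least number of intervals of length $r$ that cover $\Theta$.

### Sufficiency

The case $s>1/2$ follows from Sobolev embedding. Otherwise, by decreasing $s$ if necessary, we may assume that $1/4\le s<1/2$ and $s>\beta/2$.

The proofs in [CLV, Sh] split $\Theta$ into short intervals and sum the resulting estimates. We instead treat the points where the supremum is attained as a single fractal measure in space-time. We then use a kernel estimate of the type used in [Sj, BBCR]: uniformly in $A>0$,
$$\Big|\int_{|\xi|\le A}e^{i(y\xi+t|\xi|^a)}|\xi|^{-2s}\,d\xi\Big|\lesssim(|y|+|t|^{1/a})^{2s-1}.\tag{21}$$

To prove (21), rescale so that $|y|+|t|^{1/a}=1$. By symmetry it suffices to integrate over $\xi>0$. The range $\xi\le1$ contributes $O(1)$. For $\xi\ge1$ we have $|y|+a|t|\xi^{a-1}\gtrsim1$.

The set where these two summands are within a factor $2$ of each other is empty or an interval on which $\xi\sim\xi_0\ge1$. There the phase has second derivative $\gtrsim\xi_0^{-1}$ in absolute value, so van der Corput's lemma gives $O(\xi_0^{1/2-2s})=O(1)$. On the at most two remaining intervals, the first derivative is monotone and $\gtrsim1$ in absolute value, which again gives $O(1)$. This proves (21).

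Now take measurable $t(x)\in[-1,1]$ and $\theta(x)\in\Theta$ for $x\in(-1,1)$, and put $z(x)=(x+t(x)\theta(x),t(x))$. If $|z(x')-(y_0,t_0)|\le r$ and $|t_0|\le1$, then $x'$ is within $O(r)$ of $y_0-t_0\Theta$. Hence, for $r\lesssim1$,
$$|\{x':|z(x')-z(x)|\le r\}|\lesssim r\,\mathcal N(r)\lesssim_\varepsilon r^{1-\beta-\varepsilon}.$$

Consider the operator
$$\mathcal Ag(x)=\int_{|\xi|\le A}e^{iz(x)\cdot(\xi,|\xi|^a)}|\xi|^{-s}g(\xi)\,d\xi .$$
Since $|t|^{1/a}\gtrsim|t|$ for $|t|\le2$, (21) bounds the kernel of $\mathcal A\mathcal A^*$ by $C|z(x)-z(x')|^{2s-1}$. For $\varepsilon<2s-\beta$,
$$\sup_x\int_{-1}^1|z(x)-z(x')|^{2s-1}\,dx'\lesssim\sum_{r\lesssim1\text{ dyadic}}r^{2s-\beta-\varepsilon}<\infty .$$
By Schur's test, $\mathcal A:L^2(\mathbb R)\to L^2(-1,1)$ is bounded, uniformly in $A$, $t(\cdot)$ and $\theta(\cdot)$. This is the maximal estimate.

### Necessity

Fix a small $T>0$. We verify the hypothesis of Lemma 8 in each of the two cases.

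Suppose $s<\beta/2$. Put $\widehat f=r\,e^{-iT|\xi|^a}1_{[0,1/r]}$ with $r$ small. Then $\|f\|_{H^s}^2\lesssim r^{1-2s}$, and $|U_Tf|\gtrsim1$ on $[-r,r]$. So $\sup_{\theta\in\Theta}|U_Tf(x+T\theta)|\gtrsim1$ on $-T\Theta+[-r,r]$, a set of measure $\gtrsim_Tr\,\mathcal N(r)$. The ratio in Lemma 8, for a fixed multiple of $f$, is $\gtrsim_T\mathcal N(r)r^{2s}$. This is unbounded as $r\to0$, by the definition of $\beta$.

Suppose $s<1/4$. We use the example of [DK, Sj]. Fix $\theta\in\Theta$, and put $\widehat f=\lambda^{-1/2}1_{[\lambda,\lambda+\lambda^{1/2}]}$. By Taylor's theorem, $|U_tf(x+t\theta)|\gtrsim1$ when
$$0<t\le c_0\lambda^{1-a},\qquad x=-t(\theta+a\lambda^{a-1}).$$
These points $x$ fill a subinterval of $(-1,1)$ of length $\sim1$, while $\|f\|_{H^s}^2\sim\lambda^{2s-1/2}\to0$ as $\lambda\to\infty$. ∎
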